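\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Con}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Que}[equation]{Question}
\newtheorem{Eg}[equation]{Example}
\newtheorem{Convention}[equation]{Convention}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}
\newcommand{\sH}{\mathcal H}
\newcommand{\sO}{\mathcal O}
\newcommand{\fX}{\mathfrak X}
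\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\wtl}{\widetilde}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title[On the Bondal--Orlov conjecture]{On the Bondal--Orlov conjecture\\ for crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In~\cite{BO,Kaw}, Bondal, Orlov and Kawamata predicted that all crepant resolutions of a variety have the same derived category. Van den Bergh~\cite{VdB} stated the conjecture for resolutions by Deligne--Mumford stacks, with no projectivity hypothesis. In this article, we disprove that statement. We construct a projective variety with two small resolutions, by smooth proper algebraic spaces, which are not derived equivalent. The case of projective resolutions remains open.
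\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $X$ be a normal Gorenstein variety over $\C$. A resolution $\pi\colon Y\to X$ is \emph{crepant} if $\pi^*\omega_X\cong\omega_Y$. It is \emph{small} if it contracts no divisor; a small resolution is crepant. We write $D^b(Y)$ for the bounded derived category of coherent sheaves on $Y$.

For a finite group $G\subset\SL_3(\C)$, Bridgeland, King and Reid~\cite{BKR} identified the derived category of one crepant resolution of $\C^3/G$ with the equivariant derived category of $\C^3$. Craw and Ishii~\cite{CI} for abelian $G$, and Yamagishi~\cite{Yam} in general, obtained all the other projective crepant resolutions by varying a GIT parameter. The universal families then give derived equivalences between them. Jung~\cite{Jung} proposed an extension of this moduli description to relative minimal models for $G\subset\GL_3(\C)$.

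These equivalences are instances of a general prediction of Bondal--Orlov~\cite{BO} and Kawamata~\cite{Kaw}. For projective resolutions, it was proved by Bridgeland~\cite{Bri} in dimension three and by Kawamata~\cite{Kawtoric} in the toric case. These proofs use a polarisation, but the conclusion does not mention one. In his ICM survey, Van den Bergh drops the projectivity hypothesis and states the prediction as follows.

\begin{Con}[{\cite[Conjecture~1.2]{VdB}}]\label{Con:BO}
Let $Y$ and $Y'$ be crepant resolutions of a normal Gorenstein variety $X$, by schemes or Deligne--Mumford stacks. Then there is an equivalence $D^b(Y)\simeq D^b(Y')$ which is linear over $X$.
\end{Con}

Two neighbouring statements were disproved recently: the embedding predicted for $K$-inequalities~\cite{ZZ}, and the uniqueness of strongly crepant categorical resolutions~\cite{Min}. We show that Conjecture~\ref{Con:BO} itself is false, even if linearity is not required.

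\begin{Thm}[Main Theorem]\label{Thm:main}
There exist a normal Gorenstein projective variety $X$ and two small resolutions $Y\to X\leftarrow Y'$, where $Y$ and $Y'$ are smooth proper algebraic spaces, such that $D^b(Y)$ and $D^b(Y')$ are not equivalent as $\C$-linear triangulated categories.
\end{Thm}

Thus $Y$ and $Y'$ are compact Moishezon manifolds which are isomorphic in codimension one. Both resolutions are \'etale locally toric. The proof also gives a statement about varieties.

\begin{Cor}\label{Cor:toric}
There exist a Gorenstein toric variety $X_0$, a finite group $\Gamma$ acting by toric automorphisms, and two $\Gamma$-invariant small toric resolutions of $X_0$ between which there is no $\Gamma$-equivariant $X_0$-linear derived equivalence.
\end{Cor}

So even for toric varieties, equivalences between crepant resolutions cannot be constructed functorially from the two resolutions alone.

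\subsection{Overview of the article}
We use triangulations of cones spanned by the edges of bipartite graphs. The proof has two parts:
\begin{enumerate}
\item for a suitable finite family of graphs, each with two triangulations, there are no isomorphisms of equivariant $K$-groups compatible with all faces and all isomorphisms between them (Theorem~\ref{Thm:no system});
\item all these isomorphisms of faces occur as monodromy on one variety $X$, and a derived equivalence would then produce such a compatible system (Proposition~\ref{Prop:descent}).
\end{enumerate}

For (i), Section~\ref{Sec:networks} attaches an integer, the \emph{winding number}, to an automorphism of the $K$-group associated with a directed network. In Section~\ref{Sec:main} we pass to cyclic covers of prime degree $p$ and reduce modulo $p$. This forces linear relations among winding numbers. The relations imply that an even number equals an odd number.

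The motivation comes from mirror symmetry, where derived equivalences correspond to paths avoiding a discriminant (see~\cite{BH}). The winding number imitates the number of turns made by a signed sum over the paths of the network. This picture is not used in the proofs.

Several tools are borrowed. Our cones are the cones over Postnikov's root polytopes~\cite{Pos}, and mixed cells come from~\cite{HS}. The reduction modulo $p$ is the Brauer quotient~\cite{Bro}, used as in Smith theory~\cite{Tre}. Part (ii) uses a theorem of Herwig~\cite{Her}, the Godeaux--Serre construction in the form of~\cite{KV}, and the derived invariance of the canonical ring~\cite[Proposition~6.1]{Huy}.

\section{Bipartite graphs and natural systems}

\subsection{Cones and triangulations}
In this section, we fix notation for the toric resolutions that we use (see e.g.\ \cite{CLS,DRS} and \cite[Section~12]{Pos}).

A \emph{graph} $H$ is finite, simple and bipartite. Its vertices are divided into \emph{rows} and \emph{columns}. We identify the edge $uc$ with the vector $\epsilon_u+\epsilon_c$ in the free abelian group on the vertices. The edges span a lattice $N_H$, with dual $M_H$, and a cone $C_H$. Every edge spans a ray of $C_H$. A set of edges is linearly independent if and only if it is a forest, and then it is part of a basis of $N_H$. A subgraph is a \emph{face} if it consists of all the edges in a face of $C_H$. Every induced subgraph is a face.

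\begin{Def}
A \emph{triangulation} of $H$ is a set $\Sigma$ of forests, closed under taking subsets, such that each point of $C_H$ is a strictly positive combination of the edges of exactly one member of $\Sigma$.
\end{Def}

Thus $\Sigma$ is a smooth fan. It defines a small resolution $Y_\Sigma$ of the Gorenstein affine toric variety of $C_H$. A triangulation restricts to each face. If $C_H$ is a product of faces, then $\Sigma$ is the product of its restrictions.

A \emph{cycle} means a simple cycle. Orienting each edge from its row to its column, we regard a cycle as an element of $H_1(H,\Z)$, up to sign. A real function $\omega$ on the edges defines the \emph{regular subdivision} of $C_H$. Its \emph{cells} are the subgraphs
\[
\{uc \mid \omega(uc)=\phi(c)-\phi(u)\},
\]
where $\phi$ is a function on the vertices with $\omega(uc)\geq\phi(c)-\phi(u)$ for every edge with row $u$ and column $c$. Note that $\omega$ vanishes on every cycle contained in a cell. If $\omega$ vanishes on no cycle, then the subdivision is a triangulation, and it depends only on the signs of $\omega$ on oriented cycles.

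\begin{Lem}\label{Lem:unique}
Let $\Sigma$ be a triangulation.
\begin{enumerate}
\item A set of vertices has at most one perfect matching in $\Sigma$.
\item Let $\tau\in\Sigma$ be a tree and $c$ a column outside $\tau$. At most one edge $e$ from $c$ to $\tau$ satisfies $\tau\cup e\in\Sigma$.
\end{enumerate}
\end{Lem}
\begin{proof}
Two perfect matchings of the same set have the same sum, which gives (i). In (ii), the difference of two such edges $e,e'$ lies in the span of $\tau$. So for $n\gg0$ the point $e+n\sum_{f\in\tau}f$ is a strictly positive combination both of $\tau\cup e$ and of $\tau\cup e'$.
\end{proof}

\subsection{Equivariant $K$-theory}
Let $k$ be $\Z$ or $\F_p$. For a set $\tau$ of edges, put $\delta_\tau=\prod_{e\in\tau}(1-x_e)$. Define
\[
K(\Sigma)=k[x_e^{\pm1}\mid e\in H]\big/(\delta_\tau\mid\tau\notin\Sigma).
\]
This is an algebra over $R_H=k[M_H]$ via $m\mapsto\prod_e x_e^{m(e)}$. For $k=\Z$ it is the torus equivariant Grothendieck ring of $Y_\Sigma$~\cite[Section~6]{VV}. It has the $k$-basis
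\begin{equation}\label{Eq:basis}
\prod_{e\in\tau}(1-x_e^{n_e}),\qquad \tau\in\Sigma,\quad n_e\in\Z\setminus\{0\}.
\end{equation}

We \emph{restrict} an element to a face, or to a member of $\Sigma$, by setting $x_e=1$ for all the other edges. For a maximal $\sigma\in\Sigma$, the restriction $f(\sigma)$ lies in $k[x_e^{\pm1}\mid e\in\sigma]=R_H$. By~\eqref{Eq:basis}, the values $f(\sigma)$ determine $f$.

For a vertex $u$, put $t_u=\prod_{e\ni u}x_e\in R_H$. Suppose that $H$ is connected. Then the $t_u$ generate $M_H$, with the single relation that the product over the rows equals the product over the columns. If $e$ is an edge of a maximal $\sigma$ and $A$ is either component of $\sigma\setminus e$, then
\begin{equation}\label{Eq:cut}
x_e(\sigma)^{\pm1}=\prod_{\text{rows }u\in A}t_u\ \cdot\prod_{\text{columns }c\in A}t_c^{-1}.
\end{equation}

\begin{Def}
Let $\Sigma,\Sigma'$ be triangulations of $H$. An $R_H$-linear isomorphism $\Phi\colon K(\Sigma)\to K(\Sigma')$ is \emph{admissible} if:
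\begin{enumerate}
\item for each face $F$, it induces an isomorphism $\Phi_F\colon K(\Sigma|_F)\to K(\Sigma'|_F)$;
\item $\Phi_e$ is the identity for each edge $e$.
\end{enumerate}
\end{Def}

If a face $F$ is a forest, then $\Phi_F$ is multiplication by a unit of $R_F$, so it is the identity by (ii).

\begin{Def}
A \emph{marked graph} is a graph with an ordered pair of triangulations $(\Sigma,\Sigma')$. Let $\sF$ be a family of marked graphs. A \emph{natural system} on $\sF$ consists of an admissible isomorphism $\Phi\colon K(\Sigma)\to K(\Sigma')$ over $\Z$ for each member, with the following property. Every isomorphism $F_1\to F_2$ between induced subgraphs of members which preserves the rows and both triangulations carries $\Phi_{F_1}$ to $\Phi_{F_2}$.
\end{Def}

Let $f\mapsto\overline f$ be the involution $x_e\mapsto x_e^{-1}$. For an admissible $\Phi$, put
\begin{equation}\label{Eq:Psi}
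\overline\Phi(f)=\overline{\Phi(\overline f)},\qquad \Psi=\overline\Phi^{\,-1}\circ\Phi.
\end{equation}
Then $\Psi$ is an admissible automorphism of $K(\Sigma)$. In a natural system, the maps $\Psi$ are compatible with the same isomorphisms as the maps $\Phi$.

\subsection{Brauer quotients}
Let $G$ be a group of prime order $p$. For a $\Z[G]$-module $V$, put
\[
\Br V=V^G\Big/\Big(\sum_{\gamma\in G}\gamma\Big)V.
\]
This is a functor, and it takes rings to rings. If $G$ permutes a basis of $V$, then the fixed basis elements form an $\F_p$-basis of $\Br V$.

Suppose that $G$ acts on a graph $\wtl H$, preserving the rows and a triangulation $\wtl\Sigma$. Assume that the orbits of vertices and edges form a simple graph $H$. Write $\wtl\tau$ for the preimage of a set $\tau$ of edges of $H$.

\begin{Lem}\label{Lem:Brauer}
With the notation above:
\begin{enumerate}
\item $\Sigma=\{\tau\mid\wtl\tau\in\wtl\Sigma\}$ is a triangulation of $H$;
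\item the rule $x_e\mapsto\prod_{f\in\wtl e}x_f$ identifies $K(\Sigma)$ and $R_H$ over $\F_p$ with $\Br K(\wtl\Sigma)$ and $\Br R_{\wtl H}$, commutes with restrictions, and sends $\delta_\tau$ to $\delta_{\wtl\tau}$;
\item if $\Psi$ is an admissible automorphism of $K(\wtl\Sigma)$ over $\Z$ commuting with $G$, then $\Br\Psi$ is an admissible automorphism of $K(\Sigma)$ over $\F_p$.
\end{enumerate}
\end{Lem}
\begin{proof}
A point of $C_H$ has a unique invariant lift to $C_{\wtl H}$. The expression of this lift by a member of $\wtl\Sigma$ is unique, hence invariant. This gives (i).

In the Brauer quotient we have $\prod_{f\in\wtl e}(1-x_f^n)=1-\prod_{f\in\wtl e}x_f^n$. So the rule in (ii) sends the basis~\eqref{Eq:basis} for $\Sigma$ to the fixed part of the basis for $\wtl\Sigma$. It also identifies $M_H$ with $M_{\wtl H}^G$. This gives (ii).

The preimage of a face is a face. The preimage of an edge is moreover a forest, so $\Psi$ is the identity on it. Now (iii) follows from functoriality.
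\end{proof}

\section{Networks and winding numbers}\label{Sec:networks}

\subsection{Mixed cells and potentials}
A \emph{network} $D$ is a finite simple directed graph with no directed cycles and a unique source $s$. We speak of its \emph{nodes} and \emph{arcs}. It is \emph{two-terminal} if it has a unique sink $r\neq s$. In that case a \emph{route} is a directed path from $s$ to $r$. Every arc then lies on a route.

The graph $H(D)$ has a row $v$ and a column $v^*$ for each node $v$. It has an edge $vv^*$ for each node, and an edge $uv^*$ for each arc $u\to v$. We identify an arc with its edge. Write $R=R_{H(D)}$ and
\[
\fp=(t_{v^*}-1\mid v\neq s),\qquad \fq=\fp+(t_{s^*}-1).
\]
Then $R/\fp=k[t_v^{\pm1}\mid v\in D]$. The domain $R/\fq$ is obtained from it by imposing $\prod_v t_v=1$.

Fix a triangulation $\Sigma$ of $H(D)$. For a maximal $\sigma\in\Sigma$, let $\sigma^\circ$ be the tree obtained by deleting all the columns which are leaves of $\sigma$. The column $s^*$ is always one of them. By Lemma~\ref{Lem:unique}(ii), $\sigma$ is the only maximal member containing $\sigma^\circ$. An edge of $\sigma^\circ$ has rows on both sides, so~\eqref{Eq:cut} gives
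\begin{equation}\label{Eq:nonzero}
1-x_e(\sigma)\notin\fq\quad\text{for } e\in\sigma^\circ.
\end{equation}

\begin{Lem}\label{Lem:mixed}
There is a unique maximal member $\sigma_D\in\Sigma$ in which no column other than $s^*$ is a leaf. It consists of all the edges $vv^*$ and one arc into each node $v\neq s$.
\end{Lem}
\begin{proof}
By counting edges, the condition says that each column other than $s^*$ has degree two. We use induction, the case $D=\{s\}$ being clear. Let $v\neq s$ be a sink. Every spanning tree contains $vv^*$, so a tree as in the statement consists of $\sigma_{D-v}$, the edge $vv^*$ and one arc into $v$. Conversely, every maximal member containing $\sigma_{D-v}$ has this form. There is exactly one by Lemma~\ref{Lem:unique}(ii).
\end{proof}

We call $\sigma_D$ the \emph{mixed cell}. We say that $f\in K(\Sigma)$ is \emph{concentrated} if $f(\sigma)\in\fp$ for every maximal $\sigma\neq\sigma_D$. For example, $\delta_{\sigma_D^\circ}$ is concentrated, and its value at $\sigma_D$ is not in $\fq$.

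\begin{Prop}\label{Prop:eigenvalue}
Let $\Phi\colon K(\Sigma)\to K(\Sigma')$ be admissible, and let $L$ be the fraction field of $R/\fp$. Then $\Phi$ preserves concentrated elements, and there is a unique $\lambda(\Phi)\in L^\times$ such that
\begin{equation}\label{Eq:eigen}
(\Phi f)(\sigma'_D)=\lambda(\Phi)\,f(\sigma_D)\quad\text{in } L
\end{equation}
for all concentrated $f$. If $\Sigma=\Sigma'$, then $\lambda(\Phi)$ is a unit of $R/\fp$.
\end{Prop}
\begin{proof}
The element $\delta_{\sigma^\circ}$ vanishes at every maximal member except $\sigma$, where its value is not in $\fp$. So the injection $K(\Sigma)\to\prod_\sigma R$ becomes an isomorphism after localising at $\fp$. Hence $K(\Sigma)\otimes_RL=\prod_\sigma L$.

Let $I$ be the ideal of elements which vanish on each face $H(D)-v^*$ with $v\neq s$. If $v^*$ is a leaf of $\sigma$ with edge $e$, then $x_e(\sigma)=t_{v^*}$. So $f(\sigma)$ is divisible by $t_{v^*}-1$ for $f\in I$. Thus the elements of $I$ are concentrated. Since $\delta_{\sigma_D^\circ}\in I$, the image of $I$ in $\prod_\sigma L$ is a nonzero ideal $\mathfrak a\subset R/\fp$, placed in the coordinate $\sigma_D$.

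As $\Phi$ is admissible, it maps $I$ onto the corresponding ideal $I'$. So $\Phi\otimes L$ maps the coordinate line of $\sigma_D$ to that of $\sigma'_D$, by a scalar $\lambda$ with $\lambda\mathfrak a=\mathfrak a'$. If $\Sigma=\Sigma'$, then $\lambda$ and $\lambda^{-1}$ are integral over the normal domain $R/\fp$, so they belong to it.
\end{proof}

\begin{Def}
Let $\Psi$ be an admissible automorphism of $K(\Sigma)$. Write
\[
\lambda(\Psi)=c\prod_{v\in D}t_v^{\,g_D(v)},\qquad c\in k^\times.
\]
The function $g_D$ is the \emph{potential} of $\Psi$. If $D$ is two-terminal, then $w(D)=w(D;\Psi)=g_D(r)$ is the \emph{winding number}.
\end{Def}

These are integers, also when $k=\F_p$. For an induced subnetwork, we use the restrictions of $\Sigma$ and $\Psi$.

\begin{Lem}\label{Lem:local}
If a subnetwork $D'$ contains all the ancestors of its nodes, then $g_D|_{D'}=g_{D'}$. In particular, $g_D(v)=0$ if there is only one directed path from $s$ to $v$.
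\end{Lem}
\begin{proof}
We may assume that $D'=D-v$ for a sink $v$. By the proof of Lemma~\ref{Lem:mixed}, $f=\delta_{\sigma_{D'}^\circ}$ vanishes at every maximal member except $\sigma_D$. Restrict~\eqref{Eq:eigen} for this $f$ to $H(D')$. This sets $t_v=t_{v^*}=1$ and gives~\eqref{Eq:eigen} for $D'$. For the last assertion, take for $D'$ the path from $s$ to $v$. Then $H(D')$ is a tree, on which $\Psi$ is the identity.
\end{proof}

\subsection{Opposite networks}
Let $D$ be two-terminal, and let $D\op$ be obtained by reversing all the arcs. Then $H(D\op)$ is $H(D)$ with rows and columns exchanged. So the same $\Sigma$ and $\Psi$ define $w(D\op)$.

\begin{Prop}\label{Prop:op}
We have $w(D\op)=w(D)$.
\end{Prop}
\begin{proof}
For a route $\pi$, let $\mu_\pi$ consist of the arcs of $\pi$ and the edges $vv^*$ with $v\notin\pi$. This is a perfect matching of the vertices other than $s^*$ and $r$. Each of $\sigma_D$ and $\sigma_{D\op}$ contains some $\mu_\pi$. By Lemma~\ref{Lem:unique}(i), they contain the same one, say $\mu$.

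Call a node a \emph{cut node} if it lies on every route; this includes $s$ and $r$. Let $\nu$ consist of $\mu$ and the edges $vv^*$ for the cut nodes $v$. Then $\nu\subset\sigma_D\cap\sigma_{D\op}$, and $\nu$ meets every vertex. All the $\mu_\pi$ have the same sum, and every edge outside $\nu$ lies in one of them. So the sum of the edges of $\nu$ is an interior point of $C_{H(D)}$, and the orbit closure of $\nu$ in $Y_\Sigma$ is complete. By the localisation formula for its equivariant Euler characteristic,
\[
\chi(f):=\sum_{\sigma\supset\nu}\frac{f(\sigma)}{\delta_{\sigma\setminus\nu}(\sigma)}\in R
\]
for all $f\in K(\Sigma)$, where $\sigma$ runs over maximal members. This holds over $\Z$, and hence over $\F_p$.

Since $\nu$ meets every column, $\delta_\nu$ is concentrated, and $\sigma\setminus\nu\subset\sigma^\circ$ for $\sigma\supset\nu$. So the denominators are not in $\fp$, and
\[
\chi(\Psi\delta_\nu)=\lambda(\Psi)\,\chi(\delta_\nu),\qquad
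\chi(\delta_\nu)=\frac{\delta_\nu(\sigma_D)}{\delta_{\sigma_D\setminus\nu}(\sigma_D)}\quad\text{in } L.
\]
Let $\rho\colon R\to k[q^{\pm1}]$ send $t_r$ and $t_{s^*}$ to $q$, and all the other $t_u$ to $1$. It kills the ideal $\fp$ of $D$ and that of $D\op$. Applying the first equality to both networks, we get
\[
q^{w(D)}\rho(\chi(\delta_\nu))=\rho(\chi(\Psi\delta_\nu))=q^{w(D\op)}\rho(\chi(\delta_\nu)).
\]

It remains to show that $\rho(\chi(\delta_\nu))\neq0$. For $v\neq s$, the two edges of $\sigma_D$ at $v^*$ have inverse values modulo $\fp$. If $v$ is not a cut node, then exactly one of them is in $\nu$, and together they contribute a unit. So modulo $\fp$, the element $\chi(\delta_\nu)$ is a unit times the product of $1-x_e(\sigma_D)$ over the edges of $\sigma_D$ at the columns of cut nodes. Each such edge separates $s^*$ from $r$ in $\sigma_D$. Thus $\rho(x_e(\sigma_D))=q^{\pm1}$ by~\eqref{Eq:cut}.
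\end{proof}

\subsection{Lenses and series compositions}
\begin{Eg}\label{Eg:lens}
A \emph{lens} is a two-terminal network consisting of two routes which meet only at $s$ and $r$. Let their lengths be $\ell_1,\ell_2$. Its graph is a cycle with two pendant edges $ss^*$ and $rr^*$. For lengths $1$ and $2$, the toric variety is a threefold node times $\C^2$.

The two routes give the two perfect matchings $\mu_1,\mu_2$ of the cycle, and the only relation among the edges is $\sum_{\mu_1}e=\sum_{\mu_2}e$. So there are two triangulations: $\Sigma_i$ consists of the sets of edges not containing $\mu_{3-i}$. It is the regular subdivision for any weight on the arcs, extended by zero, which makes the $i$th route the lighter one. The element $\kappa_i=\delta_{\mu_i}\in K(\Sigma_i)$ has the following properties.
\begin{enumerate}
\item It is concentrated. It is not a zero divisor, since every maximal member contains $\mu_i$.
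\item It generates the ideal of elements vanishing on all the faces which are forests. Indeed, these faces are the members of $\Sigma_i$ not containing $\mu_i$, so this follows from~\eqref{Eq:basis}.
\item It lies in $\fm K(\Sigma_i)$, where $\fm\subset R$ is generated by all the $t_u-1$. Indeed, modulo $\fm$ the variables of consecutive edges of the cycle are inverse to each other, so $\kappa_i$ is a unit times $\delta_{\mu_{3-i}}=0$.\hfill$\lozenge$
\end{enumerate}
\end{Eg}

\begin{Lem}\label{Lem:parity}
Let $D$ be a lens and $\Phi\colon K(\Sigma_i)\to K(\Sigma_j)$ an admissible isomorphism over $\Z$. For $\Psi$ as in~\eqref{Eq:Psi}, we have $w(D;\Psi)\equiv\ell_i+\ell_j\pmod 2$.
\end{Lem}
\begin{proof}
Let $\sigma,\sigma'$ be the two mixed cells. By Example~\ref{Eg:lens}(ii), $\Phi$ maps the ideal $(\kappa_i)$ onto $(\kappa_j)$. So $\lambda(\Phi)=u\,\kappa_j(\sigma')/\kappa_i(\sigma)$ for a unit $u$ of $R/\fp$. Therefore
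\[
\lambda(\Psi)=\lambda(\Phi)\big/\overline{\lambda(\Phi)}
=u^2\prod_{e\in\mu_j}x_e(\sigma')\prod_{e\in\mu_i}x_e(\sigma)^{-1}.
\]
By~\eqref{Eq:cut}, the exponent of $t_r$ in $x_e(\sigma)$ is $\pm1$ if $e$ separates $s^*$ from $r$ in $\sigma$, and $0$ otherwise. The edges of $\mu_i$ which do so are the $\ell_i$ arcs of the $i$th route. The same holds for $\mu_j$ and $\sigma'$.
\end{proof}

For two-terminal networks, the \emph{series composition} $D_1D_2$ identifies the sink of $D_1$ with the source of $D_2$.

\begin{Prop}\label{Prop:series}
Let $D=D_1D_2$, where $D_1$ is a single arc or a lens. Then $w(D)=w(D_1)+w(D_2)$ for every admissible automorphism $\Psi$.
\end{Prop}
\begin{proof}
Let $m$ be the common node. The faces $H_1=H(D_1)$ and $H_2=H(D_2)-m^*$ meet only in the row $m$, and $C_{H(D)}$ is their product. So $K(\Sigma)=K_1\otimes K_2$ and $R=R_1\otimes R_2$. The mixed cell is $\sigma_1\cup\sigma_2$, where $\sigma_1=\sigma_{D_1}$ and $\sigma_2=\sigma_{D_2}^\circ$. Put $\delta=\delta_{\sigma_2}$. Define an $R_1$-linear map
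\[
P\colon K_1\to K_1\otimes R_2
\]
by restricting $\Psi(a\delta)$ to $\sigma_2$ in the second factor.

Let $F$ be a face of $H_1$ which is a forest. Each $a\in K_1$ agrees on $F$ with an element of $R_1$. Applying admissibility to the face $F\cup H_2$, we see that $P(a)-aP(1)$ vanishes on $F$. Thus
\[
P(a)=aP(1)+\kappa A(a)
\]
for an $R_1$-linear map $A$. Here $\kappa$ is the element of Example~\ref{Eg:lens} if $D_1$ is a lens. If $D_1$ is an arc, we take $\kappa=1$ and $A=0$. In both cases $\kappa\delta$ is concentrated and $\kappa(\sigma_1)\notin\fp$. Applying~\eqref{Eq:eigen} to $\kappa\delta$ and cancelling $\kappa(\sigma_1)$ gives
\[
\lambda(\Psi)\,\delta(\sigma_2)\equiv\big(P(1)+A(\kappa)\big)(\sigma_1)\pmod{\fp}.
\]

Now reduce modulo the augmentation ideal $\fm$ of $R_1$. The resulting ring is the domain $R/\fq$ of the network $D_2$. The term $A(\kappa)$ vanishes by Example~\ref{Eg:lens}(iii). The other term becomes $(\Psi_{H_2}\delta)(\sigma_2)$, which equals $\lambda(\Psi_{H(D_2)})\,\delta(\sigma_2)$ by~\eqref{Eq:eigen} for $D_2$. We may cancel $\delta(\sigma_2)$ by~\eqref{Eq:nonzero}. It follows that $g_D-g_{D_2}$ is constant on $D_2$. By Lemma~\ref{Lem:local}, its value at $m$ is $w(D_1)$.
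\end{proof}

\section{Main theorem}\label{Sec:main}

\subsection{Cyclic covers of networks}
Our first aim is the following.

\begin{Thm}\label{Thm:no system}
There is a finite family of marked graphs which has no natural system.
\end{Thm}

\begin{Convention}
Until this is proved, we suppose that a natural system is given on all the marked graphs that we mention. Winding numbers refer to the maps $\Psi$ of~\eqref{Eq:Psi}. The contradiction will involve finitely many marked graphs, chosen independently of the system. These form the required family.
\end{Convention}

A \emph{weighted network} is a two-terminal network $D$ with two real functions $\omega,\omega'$ on its arcs, each having $\Q$-linearly independent values. We give the edges $vv^*$ weight zero. Then neither function vanishes on a nonzero element of $H_1(H(D),\Z)$.

A \emph{pattern} is a finite set with a length function $\ell\geq2$ and two total orders. The pattern $S(D)$ is the set of routes of $D$, ordered by increasing $\omega$ and by increasing $\omega'$. We only use weighted networks whose routes have length at least two.

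For a pattern $S$, let $\Theta(S)$ be the network with one route of length $\ell(\alpha)+1$ for each $\alpha\in S$, these routes being disjoint except at their ends. Mark it by the regular subdivisions for weights inducing the two orders. Every cycle is a difference of two routes, so the marking depends only on $S$. Define
\[
W(S)=w(\Theta(S)).
\]

Let $D$ be a weighted network. Choose a prime $p$ and a function $h$ from the arcs to $G=\Z/p$ which has distinct sums on distinct routes. For instance, take distinct powers of $2$ and a large $p$. The cover $\wtl D$ has nodes $D\times G$, and an arc $(u,i)\to(v,i+h(a))$ for each arc $a\colon u\to v$ and each $i\in G$. We define $H(\wtl D)$ as for networks and pull back the weights.

Let $\wtl D^+$ be the network obtained by adding a source $0$, with an arc of weight zero to each $(s,i)$. Its quotient by $G$ is the series composition $D^+$ of an arc and $D$.

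\begin{Lem}\label{Lem:refine}
The regular subdivision of $H(\wtl D)$ defined by $\omega$ is refined by a $G$-invariant triangulation. Every such triangulation extends to a $G$-invariant triangulation refining the regular subdivision of $H(\wtl D^+)$.
\end{Lem}
\begin{proof}
Let $\widehat H\to H(D)$ be the universal abelian cover. Its deck group is free abelian, so the edges of $\widehat H$ have a total order invariant under this group.

Let $Z$ be a connected subgraph of a cell. Since $\omega$ vanishes on the cycles of $Z$, they map to zero in $H_1(H(D),\Z)$. So $Z\to H(D)$ lifts to $\widehat H$, uniquely up to a deck transformation. The lift is injective, because $h$ vanishes on null-homologous closed paths. Hence the edges of $Z$ inherit a total order. These orders are compatible with passing to connected subgraphs and with the action of $G$.

The cone of a cell is the product of the cones of its components. Give it the product of the pulling triangulations~\cite[Section~4.3]{DRS} for these orders. Pulling commutes with restriction to faces, so we obtain a $G$-invariant triangulation.

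In a cell of $H(\wtl D^+)$, no cycle passes through the row $0$. Indeed, the rest of such a cycle would join $(s,i)^*$ to $(s,j)^*$ with $i\neq j$. Its image in $H(D)$ would be a closed path on which $\omega$ vanishes and $h$ does not. So the cone of the cell is the product of a cell of $H(\wtl D)$ and a smooth cone, and we take the product triangulation.
\end{proof}

A \emph{cover datum} for $D$ consists of $p$, $h$ and such triangulations of $H(\wtl D)$ for $\omega$ and $\omega'$. By naturality, $\Psi$ commutes with $G$ on this marked graph. So Lemma~\ref{Lem:Brauer} gives an integer $w(D;\Br\Psi)$.

\begin{Prop}\label{Prop:cover}
For every cover datum, $w(D;\Br\Psi)=W(S(D))$.
\end{Prop}
\begin{proof}
Let $\In(D)$ be the following network. Its nodes are the directed paths of $D$ ending at $r$, together with a source $0$. There is an arc from $0$ to each route, and an arc from each nontrivial path to the path obtained by deleting its first arc. Since $\In(D)-0$ is a tree, every cycle is a difference of two routes. So the inherited weights mark $\In(D)$, and the marking depends only on the two orders of the routes. Put $\Out(D)=\In(D\op)\op$. We first show that
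\begin{equation}\label{Eq:inout}
w(\In(D))=w(D;\Br\Psi)=w(\Out(D)).
\end{equation}

Mark $H(\wtl D^+)$ by Lemma~\ref{Lem:refine}. Its mixed cell $\wtl\sigma$ is unique, hence $G$-invariant. Its image is the mixed cell of $D^+$. The scalar $\lambda(\Psi)$ is also invariant. Apply $\Br$ to the identity~\eqref{Eq:eigen} for $f=\delta_{\wtl\sigma^\circ}$. In $\Br(R/\fp)$, the product of the $t_{(v,i)}$ over $i\in G$ is the variable $t_v$. So we obtain~\eqref{Eq:eigen} for $D^+$ and $\Br\Psi$, and
\[
g_{\wtl D^+}(r,0)=w(D^+;\Br\Psi).
\]
The right hand side is $w(D;\Br\Psi)$ by Proposition~\ref{Prop:series}, as an arc has winding number zero. By the choice of $h$, distinct paths from a node $v$ to $r$ have distinct sums. So $(r,0)$ and its ancestors form a copy of $\In(D)$, with the marking above. By Lemma~\ref{Lem:local} and naturality, the left hand side is $w(\In(D))$.

For the second equality of~\eqref{Eq:inout}, attach a new sink to $\wtl D$ instead of a new source. The same argument for the opposite networks gives $w(D\op;\Br\Psi)=w(\In(D\op))$. By naturality, $\Br\Psi$ is the same map as before. Now apply Proposition~\ref{Prop:op} to both sides.

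Finally, take the tree of directed paths of $D$ starting at $s$, and identify its leaves to a single sink. Call this network $D_1$. Its routes correspond to those of $D$. Perturbing the inherited weights, we make it a weighted network with $S(D_1)=S(D)$. As marked networks, $\Out(D_1)=\Out(D)$ and $\In(D_1)=\Theta(S(D))$. So the assertion follows from~\eqref{Eq:inout} for $D$ and for $D_1$.
\end{proof}

\subsection{Relations among winding numbers}
\begin{Prop}\label{Prop:product}
Let $D_1D_2$ be a weighted network, where $D_1$ is a lens. Then
\[
W(S(D_1D_2))=W(S(D_1))+W(S(D_2)).
\]
\end{Prop}
\begin{proof}
A cover datum for $D_1D_2$ restricts to cover data for $D_1$ and $D_2$. Apply Proposition~\ref{Prop:series} to $\Br\Psi$, and then Proposition~\ref{Prop:cover}.
\end{proof}

\begin{Prop}\label{Prop:swap}
Let $S$ be a pattern with lengths between $6$ and $9$. Let $\beta,\gamma$ be consecutive in one of the two orders, and suppose that neither is first in that order. Then exchanging them in that order does not change $W(S)$.
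\end{Prop}
\begin{proof}
We treat the first order; the proof for the second is the same. Let $\alpha$ be the first element. Form a network with one route of length $\ell(\pi)$ for each $\pi\in S\setminus\alpha$, disjoint except at the ends. Add an arc from the $i$th interior node of $\beta$ to the $j$th interior node of $\gamma$. This creates exactly one new route, of length $i+1+\ell(\gamma)-j$. All lengths from $3$ to $11$ are possible, so we can arrange that it is $\ell(\alpha)$. Call this route $\alpha$ and the network $D$.

Each route has an arc lying on no other route, so the weights of the routes can be prescribed freely. Choose $\omega'$ inducing the second order, and choose $p$ and $h$. Let $z$ be the cycle $\beta-\gamma$ of $H(D)$. Choose a weight $\omega_0$ which has $\omega_0(z)=0$, induces the first order on all other pairs, and satisfies no further rational linear relation.

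We claim that every cycle in a cell of $H(\wtl D)$ for $\omega_0$ maps to zero in $H_1(H(D),\Z)$. Its image is $nz$ for an integer $n$. Since it is closed in the cover and $h(z)\neq0$, the prime $p$ divides $n$. Suppose that $n\neq0$. Then the cycle, and so the cell, contains all $p$ lifts of every edge of $z$. Average the function $\phi$ defining the cell over $G$. We obtain a function $\phi$ on the vertices of $H(D)$ with $\omega_0(uc)\geq\phi(c)-\phi(u)$, and with equality on $z$. In particular $\phi(v)=\phi(v^*)$ at the interior nodes of $\beta$ and $\gamma$. Summing along $\alpha$ and along $\beta$ gives
\[
\omega_0(\alpha)\geq\phi(r^*)-\phi(s)=\omega_0(\beta).
\]
This is a contradiction, since $\alpha$ is first.

A small perturbation of $\omega_0$ on $D$ defines a refinement of the subdivision of $H(\wtl D)$. By the claim, it vanishes on the cycles of each cell. So it is linear on each cell, and the subdivision does not change. Take two generic small perturbations with opposite signs on $z$. They induce the two patterns in question, and they have a common cover datum. Now apply Proposition~\ref{Prop:cover}.
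\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:no system}]
For $i,j\in\{2,3\}$, let $L_{ij}$ be a weighted lens with routes of lengths $2$ and $3$, whose lighter route has length $i$ for $\omega$ and length $j$ for $\omega'$. Put $W_{ij}=W(S(L_{ij}))$. With generic weights, consider
\[
L_{22}L_{33}L_{23}\qquad\text{and}\qquad L_{23}L_{32}L_{23}.
\]
Both networks have routes of lengths $6,7,7,7,8,8,8,9$. In both, the first route for $\omega$ has length $7$ and the first route for $\omega'$ has length $8$. So there is a bijection between the two patterns which preserves lengths and both first elements. By Proposition~\ref{Prop:swap}, the two patterns have the same $W$. Then Proposition~\ref{Prop:product} gives
\begin{equation}\label{Eq:relation}
W_{22}+W_{33}=W_{23}+W_{32}.
\end{equation}

By definition, the $W_{ij}$ are the winding numbers of the four markings of the lens $D$ with lengths $3$ and $4$. By Lemma~\ref{Lem:local}, $\lambda(\Psi)=\pm t_r^{W_{ij}}$. The induced subgraph $F=H(D)-s^*$ is a cycle of length $12$ with one pendant edge $rr^*$. The tree $\sigma_D^\circ$ is the only maximal member of $\Sigma|_F$ in which every column has degree two. Restricting~\eqref{Eq:eigen} for $\delta_{\sigma_D^\circ}$ to $F$ and using~\eqref{Eq:nonzero}, we see that $W_{ij}$ is determined by $\Psi_F$, without reference to the position of $s$ in the cycle.

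The reflection of $F$ which fixes $r$ and $r^*$ preserves the rows and exchanges the two triangulations. So naturality gives $W_{22}=W_{33}$ and $W_{23}=W_{32}$. Thus $W_{22}=W_{23}$ by~\eqref{Eq:relation}. But Lemma~\ref{Lem:parity} says that $W_{22}$ is even and $W_{23}$ is odd.
\end{proof}

\subsection{The toric model}\label{Sec:toric}
Fix a family $\sF$ as in Theorem~\ref{Thm:no system}. We realise the isomorphisms between its induced subgraphs by a finite group.

\begin{Thm}[Herwig~\cite{Her}]
Let $A$ be a finite structure in a finite relational language. Then $A$ is an induced substructure of a finite structure $B$ such that every isomorphism between induced substructures of $A$ extends to an automorphism of $B$.
\end{Thm}

Let $A$ be the disjoint union of the vertex sets of the members of $\sF$. Give it a unary relation for the rows. For each $m$ up to the largest number of edges of a member, give it two $2m$-ary relations, which list the $m$-edge members of the triangulations $\Sigma$ and $\Sigma'$ respectively. For $m=1$ these record the edges. Take $B$ as in the theorem, and put $\Gamma=\Aut(B)$.

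The union $\mathbb H$ of the graphs $\gamma H$, for $\gamma\in\Gamma$ and $H\in\sF$, is bipartite. Each $\gamma H$ is an induced subgraph, hence a face. The triangulations of $\gamma H$ can be read from the relations of $B$, so they agree on overlaps. Let $\Delta$ be the fan in $N=N_{\mathbb H}$ formed by the cones $C_{\gamma H}$ and their faces. It defines a quasi-affine Gorenstein toric variety $X_0$, with torus $T$. The triangulations define two $\Gamma$-invariant small resolutions $Y_0\to X_0\leftarrow Y'_0$. Put
\[
\fX=[X_0/(T\rtimes\Gamma)].
\]

For a smooth morphism $Z\to\fX$, let $Y_Z$ and $Y_Z'$ be the pullbacks of the two resolutions. If $Z$ is a variety, these are smooth algebraic spaces, and they are small resolutions of $Z$. The \emph{strata} of $Z$ are the preimages of the points of $\fX$. We write $Z^\circ$ for the open stratum.

\subsection{Descent of equivalences}
Let $\sD(-)$ denote the $\infty$-category of quasi-coherent complexes. An equivalence $\sD(Y_Z)\to\sD(Y'_Z)$ is \emph{$Z$-linear} if it is an equivalence of $\sD(Z)$-module categories. We use three standard facts.
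\begin{enumerate}
\item Linear equivalences admit base change and satisfy smooth descent~\cite[Appendix~D]{Lur}.
\item They are given by kernels on the derived fibre product~\cite{BFN}.
\item These kernels are bounded and coherent, because $Y_Z\to Z$ is proper and an equivalence preserves perfect complexes~\cite[Theorem~1.1.3]{BNP}.
\end{enumerate}

A linear equivalence is \emph{rigidified} if it is given with an isomorphism to the identity over $Z^\circ$. The automorphisms of a linear equivalence are those of the structure sheaf of the diagonal. They form the discrete group $\sO(Z)^\times$, which injects into $\sO(Z^\circ)^\times$. So rigidified equivalences form a sheaf of \emph{sets} on smooth $\fX$-schemes.

\begin{Lem}\label{Lem:strata}
Let $V\to\fX$ be smooth and $\Xi$ a rigidified autoequivalence of $\sD(Y_V)$. Let $V_1\subset V$ be the largest open set over which $\Xi$ is the tensor product with a line bundle. Then $V_1$ is a union of connected components of strata.
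\end{Lem}
\begin{proof}
We may assume that $V$ is affine. Let $\sK$ be the kernel, pushed forward to $Y_V\times Y_V$. Since $V$ has rational singularities, $H^1(Y_V,\sO)=0$. Therefore
\[
\Ext^1(\sK,\sK)=\HH^1(Y_V)=H^0(Y_V,T_{Y_V}),
\]
and this group injects into the corresponding group over $V^\circ$.

A section $\xi$ of the relative tangent bundle $T_{V/\fX}$ gives compatible vector fields on $V$ and $Y_V$. These vector fields span the tangent spaces of the strata. The diagonal vector field $(\xi,\xi)$ defines a first order deformation of $\sK$. It is trivial over $V^\circ$, where $\sK$ is the structure sheaf of the diagonal. So it is trivial, and $(\xi,\xi)$ acts on each cohomology sheaf $\sH^i$ of $\sK$. It follows that the local flow of $(\xi,\xi)$ preserves:
\begin{enumerate}
\item the support of $\sH^i$ for $i\neq0$;
\item the support of $\mathcal I\cdot\sH^0$, where $\mathcal I$ is the ideal of the diagonal;
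\item the zero set of the first Fitting ideal of $\sH^0$.
\end{enumerate}
Outside these closed sets, $\sK$ is a locally cyclic sheaf on the diagonal with full support, that is, a line bundle on it. So $V\setminus V_1$ is the image of their union, and it is preserved by the local flow of every $\xi$.
\end{proof}

\begin{Prop}\label{Prop:descent}
Let $Z$ be a variety with a smooth surjective morphism $Z\to\fX$ whose geometric fibres are connected. Then there is no $Z$-linear equivalence $\sD(Y_Z)\to\sD(Y'_Z)$.
\end{Prop}
\begin{proof}
Suppose that $\Lambda$ is one. Over $Z^\circ$ it is the tensor product with a shifted line bundle. This line bundle extends to the smooth space $Y_Z$, so we may assume that $\Lambda$ is rigidified.

Put $V=Z\times_{\fX}Z$ and $\Xi=(\mathrm{pr}_2^*\Lambda)^{-1}\circ\mathrm{pr}_1^*\Lambda$. The strata of $V$ are connected, and each meets the diagonal $Z\subset V$. The base change of $\Xi$ to the diagonal is the identity. So $\Xi(\sO_y)\cong\sO_y$ for every point $y\in Y_V$ over the diagonal. Near such a point, the kernel is therefore a sheaf which is finite and flat of degree one over the first factor (see~\cite[Lemma~3.31, Corollary~5.23]{Huy}). It is a line bundle on the graph of a morphism, and this morphism is generically the identity. Since $Y_V\to V$ is proper, $V_1$ contains the diagonal. By Lemma~\ref{Lem:strata}, $V_1=V$.

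Thus $\Xi$, with its rigidification, is the tensor product with $\sO(E)$ for a divisor $E$ lying over $V\setminus V^\circ$. As the resolution is small, the components of $E$ are closures of strata of codimension one. Restricting to the diagonal shows that $E=0$. Hence $\mathrm{pr}_1^*\Lambda=\mathrm{pr}_2^*\Lambda$, and $\Lambda$ descends to $\fX$.

Pull it back to $[U_F/T]$, where $U_F\subset X_0$ is the affine open set of a cone $F\in\Delta$. Taking Grothendieck groups of perfect complexes gives $R_F$-linear isomorphisms
\[
\Phi_F\colon K(\Sigma|_F)\to K(\Sigma'|_F),
\]
compatible with restrictions and with $\Gamma$. For an edge $e$, the map $\Phi_e$ is multiplication by $x_e^{b_e}$, where $b_e\in\Z$ depends only on the orbit of $e$. Multiplying each $\Phi_F$ by $\prod_{e\in F}x_e^{-b_e}$ makes these maps admissible and keeps both compatibilities. By the choice of $\Gamma$, they form a natural system on $\sF$. This contradicts Theorem~\ref{Thm:no system}.
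\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:toric}]
Embed $\Gamma$ in some $\GL_n(\C)$, and put $Z=(X_0\times\GL_n(\C))/\Gamma$. The morphism $Z\to\fX$ is smooth, with fibres $T\times\GL_n(\C)$. A $\Gamma$-equivariant $X_0$-linear equivalence $\sD(Y_0)\to\sD(Y_0')$ would pull back to a $Z$-linear one.
\end{proof}

\subsection{Proof of the main theorem}
By Proposition~\ref{Prop:projective}, there is a projective variety $X_1$ of dimension $d\geq2$ with ample canonical bundle which satisfies the hypotheses of Proposition~\ref{Prop:descent}. It has canonical singularities, so $\Aut(X_1)$ is finite. Choose a point $x\in X_1^\circ$ with trivial stabiliser. Let $X$, $Y$ and $Y'$ be the blow-ups of $X_1$, $Y_{X_1}$ and $Y'_{X_1}$ at $x$. Then $Y$ and $Y'$ are small resolutions of $X$. The variety $Z=X_1\setminus\{x\}$ still satisfies the hypotheses of Proposition~\ref{Prop:descent}.

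Suppose that $D^b(Y)\simeq D^b(Y')$. The bounded derived category of an abelian category has a unique dg enhancement~\cite{CNS}. So there is a $\C$-linear equivalence $\Lambda\colon\sD(Y)\to\sD(Y')$.

Pluricanonical sections are morphisms from the identity to shifted powers of the Serre functor. Both $Y$ and $Y'$ have the canonical ring of $X_1$. So $\Lambda$ induces a graded automorphism $\alpha$ of this ring, and hence an automorphism $\varphi$ of $X_1$. For a section $f$ of positive degree, let $Y_f$ be its nonvanishing locus. This is the preimage of $(X_1)_f\setminus\{x\}$, where $(X_1)_f$ is affine. Inverting $f$, we obtain compatible equivalences
\[
\Lambda_f\colon\sD(Y_f)\to\sD(Y'_{\alpha(f)}),
\]
which act by $\alpha$ on $\HH^0(Y_f)=\sO((X_1)_f)$.

If $f(x)=0$, then $Y_f$ is proper over $(X_1)_f$, so all groups of morphisms between perfect complexes on $Y_f$ are finitely generated over $\HH^0$. If $f(x)\neq0$, then this fails for $H^{d-1}(Y_f,\sO)$. So $\alpha$ preserves the ideal of $x$. By the choice of $x$, the automorphism $\varphi$ is the identity.

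For a commutative $\C$-algebra $A$, an $A$-linear structure on $\sD(Y_f)$ is a map of $E_2$-algebras from $A$ to the Hochschild cochain complex. That complex has no negative cohomology, so the space of such maps is the discrete set of algebra maps $A\to\HH^0(Y_f)$. Hence each $\Lambda_f$ is linear over $(X_1)_f$ in a unique way. By uniqueness, these glue to a $Z$-linear equivalence $\sD(Y_Z)\to\sD(Y'_Z)$. This contradicts Proposition~\ref{Prop:descent}, and Theorem~\ref{Thm:main} is proved.\qed

\subsection{Discussions}
\subsubsection{Projectivity}
The argument says nothing against the conjecture for projective resolutions. We give up projectivity twice. The refinements in Lemma~\ref{Lem:refine} are not required to be regular, and $\Gamma$ identifies faces without regard to their weights. The spaces $Y$ and $Y'$ are then quotients by free actions, which need not be schemes.

\begin{Que}
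Does Conjecture~\ref{Con:BO} hold if both resolutions are schemes? Does it hold if both are projective \'etale locally on $X$?
\end{Que}

\subsubsection{Dimension}
The primes $p$ and the structure $B$ are large, and so is the dimension of $X$. We have not tried to minimise it.

\begin{Que}
What is the smallest dimension in which Conjecture~\ref{Con:BO} fails?
\end{Que}

\subsubsection{Quotient singularities}
Proposition~\ref{Prop:eigenvalue} uses the many faces of $C_H$. It does not apply to the simplicial cone of an abelian quotient singularity.

\begin{Que}
Is there a finite group $G\subset\SL_n(\C)$ such that some non-projective crepant resolution of $\C^n/G$ is not derived equivalent to $[\C^n/G]$?
\end{Que}

\appendix
\section{A projective variety over $\fX$}
We keep the notation of Section~\ref{Sec:toric}.

\begin{Prop}\label{Prop:projective}
There is a projective variety $X_1$ of dimension $\dim X_0+1$ with ample canonical bundle, and a smooth surjective morphism $X_1\to\fX$ with connected geometric fibres.
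\end{Prop}
\begin{proof}
Let $u\in N$ be the sum of the edges of $\mathbb H$. The convex hull of $-u$ and the edges is a pyramid with $0$ in its interior. The cones over its proper faces form a projective $\Gamma$-invariant fan containing $\Delta$. Let $E$ be the set of its cones outside $\Delta$. For $F\in E$, let $b_F$ be the sum of the primitive generators of $F$. Take the star subdivisions at the $b_F$ in order of decreasing dimension. The resulting fan is projective and $\Gamma$-invariant, with cones
\[
F_0+\Cone(b_{F_1},\ldots,b_{F_m}),\qquad F_0\subsetneq F_1\subsetneq\cdots\subsetneq F_m,
\]
where $F_0\in\Delta$ and $F_1,\ldots,F_m\in E$. Let $\overline X$ be its toric variety.

Let $U\subset X_0\times\C^E$ be the toric open set with cones $F_0\times\Cone(\epsilon_{F_1},\ldots,\epsilon_{F_m})$, for the same chains. The map $N\oplus\Z^E\to N$ with $\epsilon_F\mapsto b_F$ is bijective on the sets of cones and injective on the span of each cone. So $U\to\overline X$ is a geometric quotient by a torus $S$ acting with finite stabilisers. The group $\Pi=S\rtimes\Gamma$ acts on $U$. The projection $U\to X_0$ is smooth and surjective, and it is equivariant for the projection $\Pi\to T\rtimes\Gamma$.

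Put $d=\dim X_0+1$. Take a faithful representation $V$ of $\Pi$, and let $\PP$ be the projective space of $(V\oplus\C)^{\oplus(d+1)}$. The fixed locus in $\PP$ of a nontrivial element has codimension greater than $d$. So $\Pi$ acts freely on $U\times\PP$ outside a closed set of codimension greater than $d$. The quotient $P=(U\times\PP)/S$ is projective over $\overline X$, so $P$ and $P/\Gamma$ are projective.

Let $X_1\subset P/\Gamma$ be a $d$-dimensional intersection of general hypersurfaces of large degree. It lies in the free locus, which is smooth over $\fX$. A power of the canonical bundle of $U\times\PP$ descends to $P/\Gamma$, so $\omega_{X_1}$ is ample by adjunction.

The preimage $\wtl X_1\subset P$ is the base change of $X_1$ to $[X_0/T]$. For each $T$-orbit $O\subset X_0$, the part $P_O$ of the free locus of $P$ lying over $O$ is smooth and irreducible, of codimension less than $d$. By Bertini's theorems~\cite[Th\'eor\`eme~6.3]{Jou}, applied to its quasi-finite map to $P/\Gamma$, the intersection $\wtl X_1\cap P_O$ is transversal, nonempty and irreducible. Transversality implies that $\wtl X_1\to[X_0/T]$ is smooth. Its fibre over a point of $O$ is a torsor under a torus over $\wtl X_1\cap P_O$, so it is nonempty and connected.
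\end{proof}

\end{document}
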